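\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\cf}{cf}

\begin{document}

\title{Algebraic Independence on the Tate Curve from Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the Casorati determinant of a vector valued interpolation problem, we prove
a theorem of Lindemann--Weierstrass type for the complex and the $p$-adic Tate
curve. If $q,a_1,\ldots,a_r$ are multiplicatively independent algebraic numbers
and $|q|<1$, then at least $r/2+1$ of the numbers $E_4(q)$, $E_6(q)$,
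$\wp(a_1),\ldots,\wp(a_r)$ are algebraically independent.
\end{abstract}

\subjclass[2020]{11J85; 11J89; 33E05; 39A13; 41A05}

\maketitle

\section{Introduction}

To a Pad\'e interpolation problem on a $q$-grid one can attach a Casorati
determinant, which has a known degree and is forced to vanish along the grid.
Yamada \cite{Yam} obtained the Lax pair of an elliptic Garnier system by counting
these zeros. In this paper we apply the same count to a problem of algebraic
independence. Let $\wp(z)$ be the Weierstrass function in multiplicative form, so
that $\wp(qz)=\wp(z)$, and let $q,a_1,\ldots,a_r$ be multiplicatively independent
algebraic numbers with $|q|<1$. We prove that
\begin{gather}\label{eq:main}
\trdeg\BQ\big(E_4(q),E_6(q),\wp(a_1),\ldots,\wp(a_r)\big)\geq\frac r2+1.
\end{gather}
In particular, the values of $\wp$ at algebraic points generate a field of
infinite transcendence degree. We show the same for the infinite product
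$(z;q)_\infty$ and for the Tschakaloff function.

The left-hand side of \eqref{eq:main} is at least $1$ by a theorem of Bertrand
\cite{Bert} (see also \cite{BDGP}), and at least $2$ by Nesterenko's theorem
\cite{Nes}. To our knowledge it was not known to be unbounded. The general
theorems on large transcendence degree \cite{Wal86,Wal08} give bounds limited by
the dimension of the algebraic group, which is $2$ here. The expected value is
$r+2$, a special case of Bertolin's elliptico-toric conjecture \cite{Ber}. We do
not prove this value. The proportion $1/2$ in \eqref{eq:main} is the one known
for the additive Lindemann--Weierstrass problem on elliptic curves over
$\overline{\BQ}$ without complex multiplication \cite{Phi,Wal08,Wus}. The works
closest to ours in method are \cite{BW}, where the Gel'fond--Schneider method
gives irrationality results for theta series, and \cite{KRZ}, where a dimension
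bound for $q$-zeta values gives a special case of Bertrand's theorem. A
difference equation is also used to prove the nonvanishing of determinants in
the recent work \cite{FLSZ} on odd zeta values.

We proceed as follows. Section~\ref{section2} formulates the interpolation
problem \eqref{eq:Pade}, whose unknown coefficients are linear forms on a space
of transcendental numbers. In Section~\ref{section3}, a Casorati determinant
shows that this problem has only the trivial solution, and we deduce an
inequality between dimensions (Theorem~\ref{th:dim}). Its constant does not
depend on the number, the multiplicity or the heights of the nodes. In
Section~\ref{section4}, we combine this inequality with the group law and obtain
\eqref{eq:main} (Theorem~\ref{th:main}) and its corollaries. No criterion of
algebraic independence is needed.

\section{Formulation of the interpolation problem}\label{section2}

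Let $F$ be $\BC$ or $\BC_p$, and fix an algebraic number $q\in F$ with $0<|q|<1$.
We put $\partial=z\,d/dz$, $(z;q)_\infty=\prod_{i\geq0}(1-q^iz)$ and
\begin{gather*}
\theta(z)=(z;q)_\infty(q/z;q)_\infty,\qquad
S(z)=\sum_{m\in\BZ}\frac{q^mz}{(1-q^mz)^2},\qquad
\wp(z)=S(z)+\frac{E_2}{12},
\end{gather*}
where $E_k=E_k(q)$ is the Eisenstein series of weight $k$ with constant term $1$.
The following facts are classical \cite[Chapters~I and~V]{Sil2}. The zeros of
$\theta$ are the points of $q^{\BZ}$, the product $\theta^2\wp$ is holomorphic on
$F^*$, and
\begin{gather}
\theta(q^jz)=(-z)^{-j}q^{-j(j-1)/2}\theta(z),\qquad \wp(qz)=\wp(z),
\label{eq:quasi}\\
(\partial\wp)^2=4\wp^3-g_2\wp-g_3,\qquad g_2=E_4/12,\qquad g_3=-E_6/216.
\label{eq:ode}
\end{gather}
The map $z\mapsto(\wp(z),\partial\wp(z))$ is a group isomorphism from
$F^*/q^{\BZ}$ onto the elliptic curve \eqref{eq:ode}. The function $\wp$ takes
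each value twice modulo $q^{\BZ}$, counted with multiplicity. We write
$f(ae^\ep)$ for the formal expansion of a function $f$ at $a$ in powers of $\ep$.

Fix $\lambda\in F^*$ and put
\begin{gather*}
\psi(z)=\lambda^2\wp(z),\qquad {\bf u}(z)=\big(1,\psi(z)\big).
\end{gather*}
Let $K\subset F$ be a number field containing $q$, and let $h$ be the absolute
logarithmic Weil height. The product formula gives Liouville's inequality
\begin{gather}\label{eq:Liouville}
\log|\xi|\geq-[K:\BQ]\,h(\xi),\qquad \xi\in K^*.
\end{gather}
Hence the constant
\begin{gather*}
\kappa=\frac{[K:\BQ]\,h(q)}{\log(1/|q|)}
\end{gather*}
is at least $1$.

Fix an integer $s\geq1$ and a finite set $A\subset K^*\setminus q^{\BZ}$ whose
elements are distinct modulo $q^{\BZ}$. For a $K$-vector space $W$ we write
$W_s=W\otimes_KK[\ep]/(\ep^s)$. \emph{All dimensions are taken over $K$.} For a
finite-dimensional $K$-subspace $W\subset F^2$ and $a\in A$, we define
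\begin{gather*}
\Lambda_a(W)=\big\{\sigma(\ep)\,{\bf u}(ae^\ep)\ \big|\
\sigma\in F[\ep]/(\ep^s)\big\}\cap W_s .
\end{gather*}
This is a $K[\ep]$-module, and $\Lambda_a(W')=\Lambda_a(W)\cap W'_s$ for
$W'\subset W$. For $W\neq0$ we put
\begin{gather*}
\mu(W)=\frac1{\dim W}\sum_{a\in A}\dim\Lambda_a(W).
\end{gather*}
We call $W$ \emph{semistable} if $\mu(W')\leq\mu(W)$ for all nonzero subspaces
$W'\subset W$. The use of semistability in Diophantine arguments is due to
Faltings and W\"ustholz \cite{FW}.

Let $W^*={\rm Hom}_K(W,K)$. Given integers $n,L\geq1$, our interpolation problem
asks for a polynomial ${\bf f}(z)=\sum_{b=0}^{n-1}{\bf f}_bz^b$ with
${\bf f}_b\in W^*$ such that
\begin{gather}\label{eq:Pade}
\big\langle{\bf f}(aq^je^\ep),v(\ep)\big\rangle\equiv0\pmod{\ep^s},
\qquad a\in A,\quad 0\leq j<L,\quad v\in\Lambda_a(W).
\end{gather}
If the Taylor coefficients of $\psi$ at the points of $A$ belonged to $K$, we
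could take $W=K^2$ and ${\bf f}=(-P,Q)$. Then \eqref{eq:Pade} would be the usual
problem $\psi\sim P/Q$, with multiplicity $s$ at the nodes $aq^j$. The form
\eqref{eq:Pade} is a linear system over $K$ even when these coefficients are
transcendental.

\section{Derivation of the dimension inequality}\label{section3}

We first count the zeros of a Casorati determinant, as in \cite[Lemma~3.1]{Yam}.
Determinants of arbitrary size were used in a similar way by Guruswami and
Kopparty \cite{GK} to construct subspace designs.

\begin{Lemma}\label{lemma:Cas}
Let $W$ be semistable, $d=\dim W$ and $\mu=\mu(W)$. If $L>d$ and
$1\leq n\leq\mu(L-d)$, then the only solution of \eqref{eq:Pade} is ${\bf f}=0$.
\end{Lemma}

\begin{proof}
Suppose that ${\bf f}\neq0$ is a solution. Let $W'$ be the kernel of the linear
map $W\to K[z]$, $w\mapsto\langle{\bf f}(z),w\rangle$, and put
$l=\dim W/W'\geq1$. Choose a basis $w_1,\ldots,w_l$ of $W/W'$ whose images
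$f_1,\ldots,f_l\in K[z]$ have distinct degrees. We put
\begin{gather*}
D(z)=\det M(z),\qquad M(z)=\big(f_k(q^iz)\big)_{0\leq i<l,\ 1\leq k\leq l}.
\end{gather*}

(i) The coefficient of $z^{\sum\deg f_k}$ in $D(z)$ is a nonzero multiple of the
Vandermonde determinant of the distinct numbers $q^{\deg f_k}$. Hence $D\neq0$
and $\deg D<ln$.

(ii) Let $x=aq^j$ with $a\in A$ and $0\leq j\leq L-l$. Let $v\in\Lambda_a(W)$,
and write its image in $(W/W')_s$ as $\sum_kv_k(\ep)w_k$. The conditions
\eqref{eq:Pade} at the nodes $x,qx,\ldots,q^{l-1}x$ say that $M(xe^\ep)$
annihilates the column $(v_k)$ modulo $\ep^s$. So the kernel of $M(xe^\ep)$ on
$(K[\ep]/(\ep^s))^l$ has dimension at least
$\dim\Lambda_a(W)-\dim\Lambda_a(W')$. If $\ep^{e_1},\ldots,\ep^{e_l}$ are the
elementary divisors of $M(xe^\ep)$ over $K[[\ep]]$, this kernel has dimension
$\sum_k\min(s,e_k)$. Therefore
\begin{gather*}
{\rm ord}_{z=x}D(z)=\sum_ke_k\geq\dim\Lambda_a(W)-\dim\Lambda_a(W').
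\end{gather*}

(iii) By semistability,
\begin{gather*}
\sum_{a\in A}\big(\dim\Lambda_a(W)-\dim\Lambda_a(W')\big)
\geq\mu d-\mu(d-l)=\mu l.
\end{gather*}

The points $aq^j$ are distinct. Thus (i)--(iii) give $(L-l+1)\mu l<ln$, which
contradicts $n\leq\mu(L-d)$.
\end{proof}

Next we estimate an interpolation determinant in the sense of Laurent \cite{Lau}.
We denote by $\cf$ the coefficient of $\ep^{s-1}$. Fix a finite set
$\Sigma\subset F[\ep]/(\ep^s)$ and consider the functionals
\begin{gather}\label{eq:ell}
\ell(f)=\cf\big(\sigma(\ep)f(aq^je^\ep)\big),\qquad
a\in A,\quad 0\leq j<L,\quad \sigma\in\Sigma.
\end{gather}
In the rest of this section, $B$ and the constants implied by $O(\cdot)$ may
depend on all the fixed data, but not on $n$ and $L$.

\begin{Lemma}\label{lemma:small}
Let $L$ be sufficiently large and $n\geq2L$. Let $\Delta$ be the determinant
obtained by applying $2n$ functionals of the form \eqref{eq:ell} to the $2n$
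functions $z^b\psi(z)^i$, where $0\leq b<n$ and $i=0,1$. Then
\begin{gather*}
|\Delta|\leq|q|^{n^3/192-12n^2L}\,e^{O(n^2)}.
\end{gather*}
\end{Lemma}

\begin{proof}
We expand $\theta(z)^2\psi(z)^i=\sum_{\nu\in\BZ}t_{i,\nu}z^\nu$, so that
\begin{gather}\label{eq:expand}
\ell(z^b\psi^i)=\sum_{\nu\in\BZ}t_{i,\nu-b}\,\ell(z^\nu\theta^{-2}).
\end{gather}
Let $\rho(\nu)$ be the distance from $\nu$ to the interval $[1,n]$.

(i) By \eqref{eq:quasi} we have $t_{i,\nu+2}=q^\nu t_{i,\nu}$. So
$|t_{i,\nu}|\,|q|^{-(\nu-1)^2/4}$ depends only on $i$ and the parity of $\nu$.
Hence, for some constant $B\geq1$,
\begin{gather*}
|t_{i,\nu-b}|\leq B|q|^{\rho(\nu)^2/4},\qquad 0\leq b<n.
\end{gather*}

(ii) Again by \eqref{eq:quasi},
\begin{gather*}
\ell(z^\nu\theta^{-2})=q^{j\nu+j(j-1)}a^{\nu+2j}
\cf\big(\sigma(\ep)e^{(\nu+2j)\ep}\theta(ae^\ep)^{-2}\big).
\end{gather*}
After enlarging $B$, this has absolute value at most $B^{|\nu|+2L}|q|^{-L|\nu|}$.
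For large $L$ we have $B\leq|q|^{-L}$. Since $|\nu|\leq n+\rho(\nu)$, we get
\begin{gather*}
|\ell(z^\nu\theta^{-2})|\leq B^{2L}|q|^{-2L(n+\rho(\nu))}.
\end{gather*}

(iii) Among $2n$ distinct integers $\nu_k$, at least $n$ lie outside $[1,n]$.
The function $\rho$ takes each positive integer value twice. Hence
\begin{gather*}
\sum_{k=1}^{2n}\rho(\nu_k)^2\geq\sum_{k=1}^n(k/2)^2\geq n^3/12.
\end{gather*}

By (i) and (ii) the series \eqref{eq:expand} converges absolutely, so we may apply
the Cauchy--Binet formula. Using
\begin{gather*}
\rho^2/4-2L(n+\rho)\geq\rho^2/8-8L^2-2Ln\geq\rho^2/8-6Ln,
\end{gather*}
we obtain
\begin{gather*}
|\Delta|\leq\big((2n)!\big)^2B^{2n(2L+1)}|q|^{-12n^2L}
\sum_{\nu_1<\cdots<\nu_{2n}}\ \prod_{k=1}^{2n}|q|^{\rho(\nu_k)^2/8}.
\end{gather*}
By (iii), the last sum is at most
\begin{gather*}
|q|^{n^3/192}\Big(\sum_{\nu\in\BZ}|q|^{\rho(\nu)^2/16}\Big)^{2n}
=|q|^{n^3/192}\big(n+O(1)\big)^{2n}.
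\end{gather*}
This proves the lemma.
\end{proof}

\begin{Theorem}\label{th:dim}
For all $\lambda$, $A$, $s$ as in Section~{\rm \ref{section2}} and every
finite-dimensional $K$-subspace $W\subset F^2$, we have
\begin{gather}\label{eq:dim}
\sum_{a\in A}\dim\Lambda_a(W)\leq2500\,\kappa\,(\dim W)^2.
\end{gather}
\end{Theorem}

\begin{proof}
We must show that $\mu(W)\leq2500\kappa\dim W$ for $W\neq0$. The function $\mu$
takes finitely many values on the nonzero subspaces of $W$. Replacing $W$ by a
subspace on which it is maximal, we may assume that $W$ is semistable. Put
$d=\dim W$ and $\mu=\mu(W)$. We may also assume that $\mu>2$.

(i) The two coordinate maps $\pi_0,\pi_1\colon W\to F$ are linearly independent
over $F$. Indeed, suppose that $c_0\pi_0+c_1\pi_1=0$ with $(c_0,c_1)\neq(0,0)$,
and let $o_a$ be the order of vanishing of $c_0+c_1\psi$ at $a$. If
$\sigma(\ep){\bf u}(ae^\ep)\in\Lambda_a(W)$, then
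$\ep^{o_a}\sigma\equiv0\pmod{\ep^s}$. Hence $\dim\Lambda_a(W)\leq o_ad$. Since
$\sum_ao_a\leq2$, we get $\mu\leq2$, contrary to our assumption.

(ii) Let $L$ be large and put $n=\lfloor\mu(L-d)\rfloor$, so that $n\geq2L$. Fix
$K$-bases of $W^*$ and of the spaces $\Lambda_a(W)$. Since $\Lambda_a(W)$ is
stable under multiplication by $\ep$, the problem \eqref{eq:Pade} is equivalent to
the equations $\cf\langle{\bf f}(aq^je^\ep),v(\ep)\rangle=0$ for the basis
vectors $v$. The matrix of this system has entries
\begin{gather}\label{eq:entry}
(aq^j)^b\cf\big(e^{b\ep}\varphi(v(\ep))\big)\in K.
\end{gather}
Its $dn$ rows are indexed by $(b,\varphi)$, with $0\leq b<n$ and $\varphi$ in the
basis of $W^*$. Its columns are indexed by $(a,j,v)$. By Lemma~\ref{lemma:Cas} it
has a nonzero minor $\Omega\in K$ of size $dn$.

(iii) Each entry \eqref{eq:entry} has the form $q^{jb}a^b\sum_{i<s}\xi_ib^i$,
where $a$ and the $\xi_i$ belong to a finite set $\Xi\subset K$ independent of
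$L$. So at each place $w$ of $K$,
\begin{gather*}
|\Omega|_w\leq C_w\max(1,|q|_w)^{dn^2L}\max_{\xi\in\Xi}\max(1,|\xi|_w)^{dn^2},
\end{gather*}
where $C_w=(dn)!\,(sn^s)^{dn}$ if $w$ is archimedean and $C_w=1$ otherwise. Thus
$h(\Omega)\leq dn^2L\,h(q)+O(n^2)$, and \eqref{eq:Liouville} gives
\begin{gather}\label{eq:lower}
|\Omega|\geq|q|^{\kappa dn^2L}\,e^{-O(n^2)}.
\end{gather}

(iv) By (i), we can extend $\pi_0,\pi_1$ to an $F$-basis of
${\rm Hom}_K(W,F)=W^*\otimes_KF$. Let $\varphi$ in \eqref{eq:entry} run through
this basis instead. This multiplies $\Omega$ by the $n$-th power of a fixed
nonzero constant. All the new entries have absolute value at most $e^{O(n)}$,
because $|q^{jb}|\leq1$. Write $v=\sigma(\ep){\bf u}(ae^\ep)$. By the periodicity
of $\psi$, the entry in the row $(b,\pi_i)$ is
\begin{gather*}
\cf\big(\sigma(\ep)\,(aq^je^\ep)^b\,\psi(aq^je^\ep)^i\big)=\ell(z^b\psi^i),
\end{gather*}
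with $\ell$ as in \eqref{eq:ell} and $\sigma$ in a fixed finite set. We take the
Laplace expansion along these $2n$ rows. It has at most $2^{dn}$ terms. Each term
is the product of a determinant as in Lemma~\ref{lemma:small} and a complementary
minor of absolute value at most $e^{O(n^2)}$. Hence
\begin{gather}\label{eq:upper}
|\Omega|\leq|q|^{n^3/192-12n^2L}\,e^{O(n^2)}.
\end{gather}

Comparing \eqref{eq:lower} with \eqref{eq:upper}, we find
$n^3/192\leq(12+\kappa d)n^2L+O(n^2)$. We divide by $n^2L$ and let $L\to\infty$.
Since $n/L\to\mu$ and $\kappa d\geq1$, we get
$\mu\leq192(12+\kappa d)\leq2500\kappa d$.
\end{proof}

\begin{Remark}
The heights of the points of $A$, and of the linear relations defining the spaces
$\Lambda_a(W)$, enter only the terms $O(n^2)$. They disappear in the limit
$L\to\infty$. For this reason we may now let $A$, $s$ and $W$ grow without
estimating any height, provided that $K$ stays fixed.
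\end{Remark}

\section{Algebraic independence}\label{section4}

From now on we use only the inequality \eqref{eq:dim}. Let $r\geq1$, and let
$a_1,\ldots,a_r\in F^*$ be algebraic numbers such that $q,a_1,\ldots,a_r$ are
multiplicatively independent. We put
\begin{gather*}
K=\BQ(q,a_1,\ldots,a_r),\qquad
A_N=\big\{a_1^{m_1}\cdots a_r^{m_r}\ \big|\ 1\leq m_i\leq N\big\}.
\end{gather*}
The $N^r$ elements of $A_N$ lie outside $q^{\BZ}$ and are distinct modulo
$q^{\BZ}$. The map $P(z)=(\lambda^2\wp(z),\lambda^3\partial\wp(z))$ identifies
$F^*/q^{\BZ}$ with the curve
\begin{gather*}
y^2=4x^3-\lambda^4g_2x-\lambda^6g_3.
\end{gather*}
Write $P(a_i)=(x_i,y_i)$. Let $V_k\subset F$ be the $K$-span of the monomials of
degree at most $k$ in $\lambda^4g_2,\lambda^6g_3,x_1,y_1,\ldots,x_r,y_r$, and put
\begin{gather*}
\delta(\lambda)=\trdeg\BQ\big(\lambda^4g_2,\lambda^6g_3,
\lambda^2\wp(a_1),\ldots,\lambda^2\wp(a_r)\big).
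\end{gather*}
The $y_i$ are algebraic over this field. So by Hilbert's theorem, $\dim V_k$ is a
polynomial in $k$ of degree $\delta(\lambda)$ for large $k$.

\begin{Proposition}\label{prop:degree}
There is an integer $c\geq1$, depending only on $r$, with the following property.
Assume either that $s=1$, or that $\lambda=1$ and $s=N^2$. Then for each
$a\in A_N$ there is a unit $\sigma_a\in F[\ep]/(\ep^s)$ such that all coefficients
of $\sigma_a(\ep){\bf u}(ae^\ep)$ modulo $\ep^s$ lie in $V_{cN^2}\times V_{cN^2}$.
\end{Proposition}

\begin{proof}
We say that a point of the curve has degree at most $k$ if it equals $(X/Z,Y/Z)$
with $X,Y,Z\in V_k$ and $Z\neq0$.

(i) The points $P(a_i)$ are linearly independent over $\BZ$. In particular, the
division polynomials do not vanish at them, and the multiplication formulas
\cite[Exercise~3.7]{Sil1} show that $mP(a_i)$ has degree at most $3m^2$ for
$m\geq1$. If $x\neq x'$, the coordinates of $(x,y)+(x',y')$ are fixed polynomials
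in $x,y,x',y'$ divided by $(x-x')^3$. So such an addition multiplies the bound for
the degree by an absolute constant. By independence, the points
$\sum_{i<k}m_iP(a_i)$ and $m_kP(a_k)$ are nonzero and have different abscissas
when $k\geq2$ and all $m_i\geq1$. After $r-1$ additions we obtain
\begin{gather*}
P(a)=(X/Z,Y/Z),\qquad X,Y,Z\in V_{c'N^2},\qquad Z\neq0,
\end{gather*}
for each $a\in A_N$, with an integer $c'$ depending only on $r$. If $s=1$ we take
$\sigma_a=Z$.

(ii) Let $\lambda=1$ and $s=N^2$. We multiply by the denominator of the addition
formula before expanding, which is a classical device of Baker, Coates and
Anderson. Put $\omega=\wp(e^\ep)$ and $\omega'=d\omega/d\ep$. By \eqref{eq:ode},
$\ep^2\omega$ and $\ep^3\omega'$ are power series in which the coefficient of
$\ep^i$ is a polynomial over $\BQ$ in $g_2,g_3$ of degree at most $i$. The series
\begin{gather*}
\sigma_a=4\ep^4(Z\omega-X)^2
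\end{gather*}
has constant term $4Z^2\neq0$, and the addition formula reads
\begin{gather*}
\sigma_a\,\wp(ae^\ep)
=\ep^4\big((X+Z\omega)(4X\omega-g_2Z)-2g_3Z^2-2YZ\omega'\big).
\end{gather*}
Modulo $\ep^s$, both series have their coefficients in $V_{2c'N^2+s+1}$.

Thus $c=2c'+2$ works in both cases.
\end{proof}

\begin{Theorem}\label{th:main}
Let $q,a_1,\ldots,a_r$ $(r\geq1)$ be multiplicatively independent algebraic
numbers in $\BC$ or $\BC_p$, with $|q|<1$. Then
\begin{gather*}
\trdeg\BQ\big(E_4(q),E_6(q),\wp(a_1),\ldots,\wp(a_r)\big)=\delta(1)\geq r/2+1.
\end{gather*}
Moreover, $\delta(\lambda)\geq r/2$ for every $\lambda\in F^*$.
\end{Theorem}

\begin{proof}
Let $\lambda$ and $s$ be as in Proposition~\ref{prop:degree}. We take $A=A_N$,
$k=cN^2$ and $W=V_{2k}\times V_{2k}$. Since $V_kV_k\subset V_{2k}$, multiplication
by $\sigma_a(\ep){\bf u}(ae^\ep)$ maps $(V_k)_s$ into $\Lambda_a(W)$. This map is
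injective because $\sigma_a$ is a unit. Hence $\dim\Lambda_a(W)\geq s\dim V_k$,
and Theorem~\ref{th:dim} gives
\begin{gather*}
N^rs\dim V_k\leq10^4\kappa\,(\dim V_{2k})^2.
\end{gather*}
The constant $\kappa$ does not depend on $N$. Therefore
$N^rs=O\big(N^{2\delta(\lambda)}\big)$ as $N\to\infty$. The choice $s=1$ gives
$r\leq2\delta(\lambda)$. The choice $\lambda=1$, $s=N^2$ gives
$r+2\leq2\delta(1)$.
\end{proof}

\begin{Corollary}
Under the same assumptions, at least $r/2-1$ of the numbers
$\theta(-a_i)/\theta(a_i)$ are algebraically independent. For each of the two
functions
\begin{gather*}
(z;q)_\infty,\qquad T(z)=\sum_{m\geq0}q^{m(m-1)/2}z^m,
\end{gather*}
the values at the points of $\BQ(q)$ generate a field of infinite transcendence
degree.
\end{Corollary}

\begin{proof}
The function $\chi(z)=\theta(-z)^2/\theta(z)^2$ is $q$-periodic and has the same
divisor as $\wp(z)-\wp(-1)$. So we can choose $\lambda$ such that
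$\lambda^2\wp=\chi+\beta$ with a constant $\beta$. Put $\tau=\chi(q^{1/2})$, so
that $\chi(-q^{1/2})=1/\tau$. The roots of $4x^3-\lambda^4g_2x-\lambda^6g_3$ are
the values of $\lambda^2\wp$ at $-1$ and $\pm q^{1/2}$, namely $\beta$,
$\beta+\tau$ and $\beta+1/\tau$. Their sum is zero. Hence $\beta$, $\lambda^4g_2$
and $\lambda^6g_3$ lie in $\BQ(\tau)$, and the bound $\delta(\lambda)\geq r/2$
gives the first assertion.

By the definition of $\theta$ and by Jacobi's identity
$(q;q)_\infty\theta(-z)=T(z)+T(q/z)-1$, the quotient $\theta(-a)/\theta(a)$ is a
rational expression in the values of either function at $\pm a$ and $\pm q/a$.
After at most one prime is discarded, the prime numbers and $q$ are
multiplicatively independent. So we can take rational $a_i$ with $r$ arbitrarily
large.
\end{proof}

\begin{Corollary}\label{cor:values}
Let $F=\BC$. On the set of all nonzero algebraic numbers outside $q^{\BZ}$, the
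function $\wp$ takes at most two distinct algebraic values, and the series $S$
takes at most four.
\end{Corollary}

\begin{proof}
We take $\lambda=1$. Nesterenko's theorem \cite{Nes} states that $E_2$, $E_4$,
$E_6$ are algebraically independent for algebraic $q$ with $0<|q|<1$. So
$R=\overline{\BQ}[E_2,g_2,g_3]$ is a polynomial ring. Suppose that $\wp$
(resp.\ $S$) takes distinct algebraic values $\gamma_1,\ldots,\gamma_r$ at
algebraic points $a_1,\ldots,a_r$, which are not assumed to be independent. Then
$P(a_i)=(x_i,y_i)$ with $x_i=\gamma_i$ (resp.\ $x_i=\gamma_i+E_2/12$).

(i) The elements $y_i^2=4x_i^3-g_2x_i-g_3$ of $R$ are irreducible and pairwise
non-proportional. So for each $i$, the field ${\rm Frac}(R)(y_1,\ldots,y_r)$ has
an automorphism over ${\rm Frac}(R)$ which changes the sign of $y_i$ only. Hence a
relation $\sum_km_kP(a_k)=0$ implies $2m_iP(a_i)=0$ for all $i$.

(ii) The point $P(a_i)$ has infinite order. Otherwise its order is some $m\geq3$,
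since $y_i\neq0$. Then $\Psi_m(x_i,g_2,g_3)=0$, where $\Psi_m$ is the division
polynomial whose roots, on any smooth curve of this form, are the abscissas of the
$m$-torsion points of order greater than $2$. This is an identity in $R$. We can
specialize $E_2,g_2,g_3$ so that $y_i^2$ vanishes and the discriminant does not.
Then $x_i$ becomes the abscissa of a point of order $2$, a contradiction.

By (i) and (ii), the numbers $q,a_1,\ldots,a_r$ are multiplicatively independent.
Since $\delta(1)\leq2$ (resp.\ $\delta(1)\leq3$), Theorem~\ref{th:main} gives
$r\leq2$ (resp.\ $r\leq4$).
\end{proof}

For example, let $q=1/2$. Then $S$ takes distinct values at the odd integers
$a\geq3$. By Corollary~\ref{cor:values}, the sum $\sum_{m\in\BZ}2^m/(2^m-a)^2$ is
transcendental for all these $a$, with at most four exceptions.

\end{document}
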